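\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{problem}{Problem}
\newtheorem*{subject}{2020 Mathematics Subject Classification}
\newtheorem*{keywords}{Keywords}

\title{Secant planes and the Clifford index of real curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The gonality of a complex curve exceeds its Clifford index by 2 or 3.
For a real curve, with both invariants defined by real divisors, this
only gives a real pencil of degree about twice the Clifford index. We
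prove that every real curve of real Clifford index $c$ has a real
pencil of degree $c+O(\log c)$. This follows from an existence theorem
for real $e$-secant $(r-2)$-planes to real curves in $\mathbb{P}^r$,
which reaches the complex range $e\leq 2r-2$ up to a logarithmic term.
The same method shows that every real curve of large genus $g$ has a
real linear system of degree less than $g$ and of dimension at least a
constant times $(\log g)^2/\log\log g$.
\end{abstract}

\begin{subject}
14H51; 14P25; 55N22
\end{subject}

\begin{keywords}
real curve, real gonality, Clifford index, secant plane, Euler class
\end{keywords}

\section{Introduction}\label{section1}

Consider a real curve $X$ of genus $g$, with or without real points.
Its real gonality $\gon(X)$ is the least degree of a morphism onto
$\mathbb{P}^1$ defined over $\mathbb{R}$. Its real Clifford index
$\Cliff(X)$ is the least value of $\deg D-2\dim|D|$ on real divisors
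with $h^0(D)\geq 2$ and $h^1(D)\geq 2$. For complex curves Coppens and
Martens \cite{CM} proved that the gonality exceeds the Clifford index
by at most 3. So the special linear systems of all dimensions are
controlled by the pencils. Their proof projects a curve in
$\mathbb{P}^r$ from an $(r-2)$-plane meeting it in $2r-3$ points. Over
$\mathbb{R}$ the corresponding questions are the following.

\begin{problem}
Does a real curve in $\mathbb{P}^r$ have a real $(r-2)$-plane meeting
it in nearly $2r$ points? Is $\gon(X)$ close to $\Cliff(X)$?
\end{problem}

The two real invariants are studied in \cite{B1}, \cite{CM2} and
\cite{Mo}. The complex statement does not carry over literally. A
smooth plane curve of even degree $d\geq 6$ without real points has
$\Cliff(X)=d-4$, and it has $\gon(X)=d$ because all its real divisors
have even degree. In the other direction, taking the real or the
imaginary part of a complex rational function at most doubles its
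degree, so \cite{CM} gives $\gon(X)\leq 2\Cliff(X)+6$. As far as we
know, the factor 2 has not been improved in general.

The difficulty is that a large family of complex solutions does not
force a real one, and real solutions need not survive a deformation.
Coppens \cite{Co} constructs separating $(M-2)$-curves for which
$W^1_{g-1}(\mathbb{R})$ has isolated points, although $W^1_{g-1}$ has
dimension $g-4$. In his closing remark he explains why this obstructs
the deformation argument for the real gonality proposed in \cite{B2}.
For this reason we never deform the curve.

In Theorem \ref{Clifford} we remove the factor 2. There is an absolute
constant $C$ such that
\[
\Cliff(X)+2\leq \gon(X)\leq \Cliff(X)+C\log(\Cliff(X)+2)
\]
for every real curve whose real Clifford index is defined. The curve
need not be general, and the error depends neither on the genus nor on
the topological type. We deduce this from Theorem \ref{Secant}, which
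answers the first question of the problem up to a logarithmic term.

A second application concerns linear systems of large dimension. A
complex curve has a $g^r_{g-1}$ with $r$ about $\sqrt g$. The usual way
to obtain a real solution is to impose a Brill--Noether condition with
an odd number of complex solutions. These numbers count standard Young
tableaux, and by \cite{Ma} a diagram of size $g$ with an odd number of
standard tableaux contains no square of side greater than
$1+\log_2 g$. So parity stops at $r=O(\log g)$. In Theorem
\ref{LargeRank} we reach $r$ of order $(\log g)^2/\log\log g$ on every
real curve.

Both applications come from Proposition \ref{Divisible}, which takes
the place of the parity argument. If a secant problem has no real
solution, then certain residues, of the kind occurring in the secant
plane formula \cite[Chapter VIII]{ACGH}, are divisible by a power of 2
whose exponent grows linearly with the expected dimension. We then
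show that some of these residues have only logarithmic 2-adic
valuation.

Several ideas are taken from elsewhere. The use of Euler classes in a
complex oriented cohomology theory on a product of real projective
spaces comes from the work of Astey \cite{As} and Davis \cite{Da} on
immersions. The link between such theories and level structures is
familiar from \cite{HKR}. The control of denominators in Lemma
\ref{Valuation} adapts \cite[Theorem 2.2.5]{AKR}. The first
Stiefel--Whitney classes of bundles like those in Lemma \ref{Families}
are computed in \cite{OT}.

\section{Preliminaries and notations}\label{section2}

A \emph{real curve} is a smooth, projective, geometrically irreducible
curve over $\mathbb{R}$. Divisors, invertible sheaves and linear
systems are defined over $\mathbb{R}$, and spaces of sections are real
vector spaces. A $g^r_d$ is given by an invertible sheaf $L$ of degree
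$d$ and a subspace $V\subset H^0(L)$ of dimension $r+1$. For an
effective divisor $E$ we put $V(-E)=V\cap H^0(L(-E))$. The support of
$E$ may contain non-real points. Logarithms are to the base 2.

\begin{definition}
The \emph{real gonality} $\gon(X)$ is the least $d$ such that $X$ has a
$g^1_d$. If $X$ has a divisor $D$ with $h^0(D)\geq2$ and
$h^1(D)\geq2$, then the \emph{real Clifford index} $\Cliff(X)$ is the
minimum of $\deg D-2\dim|D|$ over those divisors.
\end{definition}

We need three independent lemmas. The first one provides families of
divisors whose bundles of sections are stably complex, for every
topological type of $X$.

A continuous family of effective divisors is a continuous map to the
real locus of a symmetric product of $X$. The \emph{reduced class} of a
real vector bundle is its class in $KO$ minus its rank. Put
$T_\gamma=(S^1\times S^1)^\gamma$, and let $H_i$ be the pull-back from
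the $i$-th factor of a complex line bundle of degree 1. Let $\eta_i$ be
the reduced class of the real bundle underlying $H_i$. It is pulled
back from $\widetilde{KO}(S^2)=\mathbb{Z}/2$, so $2\eta_i=0$.

\begin{lemma}\label{Families}
Let $L$ be an invertible sheaf on $X$ and let $e$ be an integer. There
are integers $\gamma\geq\gamma_1\geq0$ and $e'\in\{e,e+1\}$, with
$g-4\leq2\gamma\leq g+1$, such that for each $0\leq m\leq\gamma_1$ one
can find
\begin{enumerate}
\item sets $J,J'$ with $J\cup J'=\{1,\dots,\gamma\}$,
$|J\setminus J'|=m$ and $|J'\setminus J|=\gamma_1-m$;
\item divisors $E_\tau=E_0+D_\tau-D_0$ of degree $e'$, for
$\tau\in T_\gamma$, where $D_\tau$ is a continuous family of effective
divisors supported on a fixed finite union of circles in
$X(\mathbb{C})$,
\end{enumerate}
with the following property. If $B$ is a sum of sufficiently many
non-real points, then the bundle $H^0(E_\tau+B)$ has reduced class
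$\sum_{i\in J}\eta_i$, and both bundles $H^0(L(\pm E_\tau+B))$ have
reduced class $\sum_{i\in J'}\eta_i$.
\end{lemma}

\begin{proof}
The quotient of $X(\mathbb{C})$ by conjugation is a sphere with $s$
holes, $s'$ cross-caps and $h$ handles, where $s+s'+2h=g+1$. So
$X(\mathbb{C})$ contains the following mutually disjoint pieces: $s$
circles of real points, $s'$ invariant circles without real points,
and $h$ conjugate pairs of handles. To each piece we attach a family of
effective divisors $D$. For an invertible sheaf $M$ we compute the two
bundles $H^0(M|_D)$ and $H^0(M(D)|_D)$.

On a circle of real points, $D$ is a point going round once. Both
bundles on $S^1$ are non-orientable exactly when $M$ has odd degree on
the circle. On a circle without real points, $D=P+\overline P$ with
$P$ going half way round. Both bundles have rank 2 and antilinear
monodromy, so they are non-orientable.

On a pair of handles, $D=P+P'+\overline P+\overline{P'}$, where $P$ and
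$P'$ run over two circles of one handle meeting transversally once.
The two bundles on $S^1\times S^1$ underlie the complex bundles
$H^0(M|_{P+P'})$ and $H^0(M(P+P')|_{P+P'})$. Each of these is an
extension of two line bundles. One is pulled back from a circle, and
the other is topologically $\mathcal{O}(\mp P)|_{P'}$, of degree $1$ or
$-1$. So both bundles have reduced class $\eta$, the class of the
factor $S^1\times S^1$.

The family $D_\tau$ will be a sum of such families. Put
$M_0=\mathcal{O}(E_0-D_0+B)$ and $M_1=L(-E_0+D_0+B)$. Up to sign, the
three bundles of the statement have the reduced classes of
\[
H^0(M_0(D_\tau)|_{D_\tau}),\qquad
H^0((L\otimes M_0)(D_\tau)|_{D_\tau}),\qquad H^0(M_1|_{D_\tau}).
\]
These are direct sums over the pieces. A circle of real points used in
$D_\tau$ contributes the M\"obius class to the first bundle exactly
when $E_0$ has even degree on it. It does so for the other two exactly
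when $L(E_0)$ has even degree on it.

Next we convert M\"obius classes into classes $\eta_i$. For a
homomorphism $\ell:T_n\to S^1$, written additively, let $1+[\ell]$ be
the class of the pull-back of the M\"obius bundle. We have $2[\ell]=0$.
We claim there are $\ell_1,\dots,\ell_{2n+1}$ with
\begin{equation}\label{Mobius}
[\ell_1]+\dots+[\ell_{2n+1}]=\eta_1+\dots+\eta_n .
\end{equation}
For $n=0$ take $\ell_1=0$. If $t,t'$ are the coordinates of the $n$-th
factor, then $[t]+[t']+[t+t']=\eta_n$, since on $S^1\times S^1$ both
sides have $w_1=0$ and $w_2\neq0$. Moreover $[\ell]\eta_n=0$, because
this product is pulled back from $\widetilde{KO}(S^3)=0$. Tensoring the
three line bundles with the one defined by $\ell$ gives
\[
[\ell+t]+[\ell+t']+[\ell+t+t']=[\ell]+\eta_n ,
\]
and the claim follows by induction. Thus a group of $2n+1$ circles can
be parameterized by $T_n$ using the maps $\ell_i$.

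Call a circle \emph{odd} if it consists of real points and $L$ has odd
degree on it. Let $\delta$ be the number of odd circles. We use all
pairs of handles. If there are circles that are not odd, we use as
large an odd number of them as possible, as one group, and we take
$E_0$ even on the real ones. These pieces give the indices in
$J\cap J'$.

If $\delta\leq1$ we put $\gamma_1=0$. Otherwise we put
$\gamma_1=\lfloor\delta/2\rfloor-1$ and use two groups of odd circles.
The first has $2m+1$ members, on which $E_0$ is even, and gives
$J\setminus J'$. The second has $2(\gamma_1-m)+1$ members, on which
$E_0$ is odd, and gives $J'\setminus J$. On all remaining real circles
$E_0$ is even. These conditions restrict $\deg E_0$ only modulo 2, in
a way that does not depend on $m$, and this determines $e'$. Counting
the pieces gives $2\gamma\leq g+1\leq2\gamma+5$.
\end{proof}

The second lemma is of Borsuk--Ulam type. Fix $k\geq1$ and let
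$\mathbb{W}$ be the ring of Witt vectors of
$\overline{\mathbb{F}}_2$. Let $\mathbf{E}$ be Morava $E$-theory of
height $k+1$ over $\overline{\mathbb{F}}_2$. It is an even, 2-periodic,
commutative ring spectrum \cite{GH}. The ring $\mathbf{E}^0$ is a power
series ring in $k$ variables over $\mathbb{W}$ and carries the
universal deformation $+_F$ of a formal group of height $k+1$. We
normalize Euler classes of complex bundles to have degree 0. Put
\[
\Gamma=\{\pm1\}^{k+1}\subset\mathbb{T}=(S^1)^{k+1}.
\]
Then $\mathbf{E}^0(B\mathbb{T})=\mathbf{E}^0[[z_0,\dots,z_k]]$, where
$z_i$ is the Euler class of the $i$-th coordinate character $\chi_i$.

Let $\mathcal{D}$ be the quotient of $\mathbf{E}^0[[z_0,\dots,z_k]]$
classifying level 2 structures on the formal group. By Drinfeld
\cite[Proposition 4.3]{Dr}, $\mathcal{D}$ is a complete regular local
ring of dimension $k+1$, with residue field
$\overline{\mathbb{F}}_2$ and regular system of parameters
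$z_0,\dots,z_k$. By the definition of a level structure, the series
$[2](t)=t+_Ft$ is a unit times $\prod_I(t-z_I)$ over $\mathcal{D}$.
Here $I$ runs over the subsets of $\{0,\dots,k\}$ and $z_I$ is the
formal sum of the $z_i$ with $i\in I$. In particular, in $\mathcal{D}$
one has $[2](z_i)=0$ and
\begin{equation}\label{two}
2=\text{unit}\cdot\prod_{I\neq\emptyset}z_I .
\end{equation}

\begin{lemma}\label{BorsukUlam}
Let $\Lambda_0,\dots,\Lambda_k$ be complex representations of
$\mathbb{T}$ whose Euler classes $f_0,\dots,f_k$ form a regular
sequence in $\mathcal{D}$. Let $\Sigma$ be the product of their unit
spheres. If an element of $\mathbf{E}^0(B\mathbb{T})$ maps to zero in
$\mathbf{E}^0(E\Gamma\times_\Gamma\Sigma)$, then its image in
$\mathcal{D}$ belongs to $(f_0,\dots,f_k)$.
\end{lemma}

\begin{proof}
We work with modules, in the sense of \cite{EKMM}, over the commutative
ring spectrum $\mathbf{R}=F(B\mathbb{T}_+,\mathbf{E})$. Both
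$\pi_0\mathbf{R}$ and $\mathcal{D}$ are regular local rings, so the
kernel of $\pi_0\mathbf{R}\to\mathcal{D}$ is generated by a regular
sequence $a_0,\dots,a_k$. Let $\mathbf{K}$ be the smash product over
$\mathbf{R}$ of the cofibers $\mathbf{R}/a_i$. Then
$\pi_0\mathbf{K}=\mathcal{D}$ and $\pi_1\mathbf{K}=0$.

Since $\pi_1(\mathbf{R}/a_i)=0$, an endomorphism of $\mathbf{R}/a_i$ is
determined up to homotopy by the image of 1. Hence multiplication by
$a_i$ is null on $\mathbf{R}/a_i$, and therefore on $\mathbf{K}$. The
same then holds on $\mathbf{K}$ for all elements of $(a_0,\dots,a_k)$,
in particular for $[2](z_i)$.

For a $\mathbb{T}$-space $A$ put
\[
h^*(A)=\pi_{-*}\bigl(F((E\mathbb{T}\times_{\mathbb{T}}A)_+,\mathbf{E})
\wedge_{\mathbf{R}}\mathbf{K}\bigr).
\]
This receives a natural map from
$\mathbf{E}^*(E\mathbb{T}\times_{\mathbb{T}}A)$. For a complex
representation $\Lambda$ the Thom isomorphism gives a long exact
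sequence
\[
\cdots\to h^*(A)\to h^*(A)\to h^*(A\times S(\Lambda))\to\cdots,
\]
in which the first map is multiplication by the Euler class. It follows
that $h^0(\Sigma)=\mathcal{D}/(f_0,\dots,f_k)$. Furthermore
$\mathbb{T}/\Gamma$ is the product of the circles $S(\chi_i^{\otimes2})$,
whose Euler classes $[2](z_i)$ act as zero. So
$h^0(\Sigma)\to h^0(\Sigma\times\mathbb{T}/\Gamma)$ is injective. The
Borel construction of $\Sigma\times\mathbb{T}/\Gamma$ is
$E\Gamma\times_\Gamma\Sigma$. Hence the given element vanishes in
$h^0(\Sigma\times\mathbb{T}/\Gamma)$, and so in $h^0(\Sigma)$.
\end{proof}

The third lemma bounds a 2-adic valuation. Let $\mathcal{A}$ be the
ring obtained from $\mathbb{Z}_{(2)}[u_1,u_2]$ by inverting $u_1$,
$u_2$, $1+u_1$, $1+u_2$ and $1+u_1+u_2$. The \emph{constant term} of an
element of $\mathcal{A}$ is that of its Laurent expansion at the
origin. Put
\[
F_{\gamma,l,f}=(1+u_1+u_2)^\gamma\bigl((1+u_1)(1+u_2)\bigr)^l(u_1u_2)^{-f}.
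\]

\begin{lemma}\label{Valuation}
There is a finitely generated $\mathbb{Z}_{(2)}$-submodule
$\mathcal{H}\subset\mathcal{A}$ with the following property. Let
$\gamma,l,f$ be integers with $\gamma\geq0$ and $\gamma+l\geq f\geq0$.
Assume $l<0$ or $\gamma+2l\geq2f$. Then there is $\psi\in\mathcal{H}$
such that the constant term of $\psi F_{\gamma,l,f}$ has 2-adic
valuation at most $15\log(\gamma+2|l|+2f+2)$.
\end{lemma}

\begin{proof}
Let $\mathcal{S}$ be the blow-up of $\mathbb{P}^1\times\mathbb{P}^1$
over $\mathbb{Z}_{(2)}$ along the sections $(0,-1)$, $(-1,0)$ and
$(\infty,\infty)$. It is a smooth del Pezzo surface of degree 5. The
complement $\Delta$ of $\operatorname{Spec}\mathcal{A}$ is the union of
its ten lines. It has relative normal crossings, and it is ample
because $\Delta\sim-2K_{\mathcal{S}}$. Write
$\Omega^i=\Omega^i_{\mathcal{S}/\mathbb{Z}_{(2)}}(\log\Delta)$. By
Serre vanishing we can fix $m_0\geq0$ such that the three sheaves
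$\Omega^i\otimes(\Omega^2)^{-1}(m_0\Delta)$ have no higher cohomology.
We take $\mathcal{H}=H^0(\mathcal{O}(m_0\Delta))$.

Consider
$\vartheta=F_{\gamma,l,f}\,du_1\wedge du_2/(u_1u_2)$ as a rational
section of $\Omega^2$. Its divisor is supported on $\Delta$, with the
following multiplicities.
\[
\begin{array}{l|l}
u_i=0 & -f\\
u_i=-1 & l+1\\
u_i=\infty & -(\gamma+l-f)\\
1+u_1+u_2=0 & \gamma+1\\
\text{the curves over $(0,-1)$ and $(-1,0)$} & \gamma+l-f+1\\
\text{the curve over $(\infty,\infty)$} & -(\gamma+2l-2f)
\end{array}
\]
All of them are less than $n=\gamma+2|l|+2f+2$. Let $\vartheta_0$ be
the form of the same kind with parameters $(1,-1,0)$ if $l<0$, and with
parameters $(0,0,0)$ otherwise. The table shows that $\vartheta_0$ is a
regular section of $\Omega^2$ vanishing on at most five components of
$\Delta$. Let $\Delta'$ be the sum of those components. By the table
and our assumptions, $\vartheta$ has multiplicity at most 0 along every
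other component.

For a divisor $Z$ supported on $\Delta$, the sheaves $\Omega^i(Z)$ form
a complex $\Omega^\bullet(Z)$. Put
$Z=m_0\Delta-\operatorname{div}\vartheta$, and let $Z'$ be the minimum
of $Z$ and $-\Delta'$. Then $Z'$ is obtained from $-\Delta'$ in at most
five steps. Each step lowers the multiplicity of one component $C$ from
$-1$ to some $-m\geq-n$.

Consider the quotient of the two complexes in such a step. Locally
choose \'etale coordinates $x,y$ with $C=\{x=0\}$ and
$\Delta\subset\{xy=0\}$. They identify $\mathcal{O}/(x^m)$ with
$\mathcal{O}_C[x]/(x^m)$. So the quotient is a direct sum of
subcomplexes on which the Lie derivative along $x\,\partial/\partial x$
is multiplication by $i$, for $1\leq i<m$. By Cartan's formula this Lie
derivative is null-homotopic. Hence the cohomology sheaves of the
quotient are killed by $2^{\lfloor\log n\rfloor}$, and its
hypercohomology $\mathbb{H}^2$ is killed by
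$2^{3\lfloor\log n\rfloor}$.

Put $\kappa=15\lfloor\log n\rfloor$. It follows that the class of
$2^\kappa\vartheta_0$ in $\mathbb{H}^2(\Omega^\bullet(-\Delta'))$ lifts
to $\mathbb{H}^2(\Omega^\bullet(Z'))$. Map this lift to
$\mathbb{H}^2(\Omega^\bullet(Z))$. The terms of $\Omega^\bullet(Z)$
have no higher cohomology, by the choice of $m_0$. So the image is
represented by a global section of $\Omega^2(Z)$, that is, by
$\psi\vartheta$ with $\psi\in\mathcal{H}$. On
$\operatorname{Spec}\mathcal{A}$ all these complexes agree, so there
$\psi\vartheta-2^\kappa\vartheta_0$ is exact. The expansion of an exact
form has no term in $du_1\wedge du_2/(u_1u_2)$, and in $\vartheta_0$
this term has coefficient 1. Hence $\psi F_{\gamma,l,f}$ has constant
term $2^\kappa$.
\end{proof}

Finally we fix notation for residues. In the variables $z_0,\dots,z_k$
put
\[
Y=z_1\cdots z_k,\qquad \Pi=\prod_{i=1}^k(z_0+z_i),\qquad
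Q=\sum_{i=0}^k\ \prod_{i'\neq i}z_{i'} .
\]
A rational function whose denominator is a product of factors $z_i$ and
$z_0+z_i$ can be expanded as a Laurent series in $z_0$, with Laurent
polynomials in $z_1,\dots,z_k$ as coefficients. We write $\Res$ for the
coefficient of $(z_0\cdots z_k)^{-1}$. It vanishes on partial
derivatives and on homogeneous functions of degree other than $-k-1$.

\section{Existence of real secant planes}\label{section3}

\begin{theorem}\label{Secant}
There is an absolute constant $C_0$ with the following property. Let
$(L,V)$ be a $g^r_d$ on a real curve $X$ of genus $g$, and put
$\lambda=C_0\log(d+g+2)$. Let $e$ be an integer with
$1\leq e\leq\min(2r,d)-\lambda$. Assume
\[
g-d+r\geq\lambda\qquad\text{or}\qquad 2(d-e)\geq g+\lambda .
\]
Then there is an effective real divisor $E$ of degree $e$ or $e+1$ such
that $\dim V(-E)\geq2$.
\end{theorem}

For a curve embedded in $\mathbb{P}^r$ this says that $E$ lies on a
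real $(r-2)$-plane. The expected dimension of the family of $e$-secant
$(r-2)$-planes is $2r-2-e$, which explains the bound on $e$. The first
alternative says that the system is sufficiently special. For
non-special systems a condition like the second one cannot be avoided,
since a general curve has no pencil of degree $d-e$ unless
$2(d-e)\geq g+2$.

We deduce the theorem from case $(-)$ of the next proposition. Case
$(+)$ is used in Section \ref{section5}.

\begin{proposition}\label{Divisible}
Let $L$ be an invertible sheaf of degree $d$ on a real curve of genus
$g$. Let $V\subset H^0(L)$ have dimension $v\geq1$, and let $e,k\geq1$.
Assume we are in one of the following cases.
\begin{itemize}
\item[$(-)$] $\dim V(-E)<k$ for all effective divisors $E$ of degree
$e$ or $e+1$. Here we put $a=d-e$ and $b=d-g+1-v$.
\item[$(+)$] $h^0(L(E))<v+k$ for all effective divisors $E$ of degree
$e$ or $e+1$. Here we put $a=d+e$ and $b=v$.
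\end{itemize}
Put $l=\lceil b/2\rceil$. Then there are integers $\gamma\geq0$, $p$
and $q$ with
\begin{equation}\label{sizes}
g-4\leq2\gamma\leq g+1,\qquad|2p-e|\leq5,\qquad|2q-a|\leq5,
\end{equation}
such that for all $j\geq0$ and all
$P\in\mathbb{Z}_{(2)}[z_0,\dots,z_k]$ one has
\[
\Res(\omega G^NP)\equiv0\pmod{2^{j+1}},\qquad
\text{where } N=(2^{k+1}-1)j+N_0 .
\]
In the two cases $\omega$, $G$ and $N_0$ are given by
\[
\begin{array}{llll}
(-)&\omega=Q^\gamma z_0^{-p}Y^{-q}\Pi^l,&G=z_0YQ\Pi,&N_0=\binom k2,\\[3pt]
(+)&\omega=Q^\gamma z_0^{-p}Y^{-q},&G=z_0YQ,&N_0=\binom k2+kl .
\end{array}
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Secant}]
If $e\leq r-2$, any effective divisor of even degree $e$ or $e+1$ will
do. So let $e\geq r-1$ and suppose there is no such $E$. We apply case
$(-)$ of Proposition \ref{Divisible} with $k=2$. Then $b=d-g-r$,
$N=7j+1$ and $\deg G=7$.

Substitute $u_i=z_0/z_i$. There is an absolute constant $c_1\geq1$ such
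that $G^{c_1}\mathcal{H}$ consists of polynomials. Take
$j=\lceil C_1\log(d+g+2)\rceil$ and $M=N+c_1$. We choose the absolute
constant $C_1$, and then $C_0$, so large that
\[
15\log(2d+2g+9M+13)\leq j\qquad\text{and}\qquad\lambda\geq14M+26 .
\]
By \eqref{sizes} we have $\deg\omega=2\gamma-p-2q+2l\leq e/2-r+10$.
Hence $s=-3-\deg\omega-7M$ is non-negative. Substitution gives
\[
z_0z_1z_2\cdot\omega G^Mz_0^s=F_{\gamma',l',f'},
\]
where $\gamma'=\gamma+M$, $l'=l+M$ and $f'=\gamma+l-q+1+3M$.

We check the hypotheses of Lemma \ref{Valuation} using \eqref{sizes}.
First, $2f'\geq e-r-7+6M\geq0$ and $\gamma'+l'-f'=q-1-M\geq0$. If
$g-d+r\geq\lambda$, then $2l'\leq1-\lambda+2M<0$. If
$2(d-e)\geq g+\lambda$, then
\[
2(\gamma'+2l'-2f')=4q-2\gamma-4-6M\geq\lambda-15-6M\geq0 .
\]
Finally $\gamma'+2|l'|+2f'+2\leq2d+2g+9M+13$.

So there is $\psi\in\mathcal{H}$ such that the constant term of
$\psi F_{\gamma',l',f'}$ has valuation at most $j$. This constant term
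equals $\Res(\omega G^NP)$ for the polynomial $P=z_0^sG^{c_1}\psi$.
This contradicts Proposition \ref{Divisible}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Divisible}]
In the first part we turn the assumption into a nowhere vanishing
section of a complex vector bundle. In the second part the vanishing of
its Euler class gives a relation in a power series ring. In the third
part we extract the congruences from that relation.

\medskip\noindent\emph{First part of the proof.}
Take $\gamma,\gamma_1,e'$ from Lemma \ref{Families}. Fix
$0\leq m\leq\gamma_1$ and the corresponding $J,J',E_\tau$. Choose $B$
of large degree and disjoint from the supports of all $D_\tau$. Put
$A_\tau=L(\pm E_\tau)$, with the sign of the case under consideration,
and let $a'=d\pm e'$ be its degree. Define
\[
p=\gamma-\lceil(g-1-e')/2\rceil,\qquad q=\gamma-\lceil(g-1-a')/2\rceil .
\]
Then \eqref{sizes} holds.

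On $T=T_\gamma$ consider the bundles $U=H^0(E_\tau+B)$ and
$W=H^0(A_\tau(B))$. Restriction to $B$ maps each of them to a trivial
bundle of rank $\deg B$, with kernels $H^0(E_\tau)$ and $H^0(A_\tau)$.
Choose $U'$ such that $U\oplus U'=\mathbb{R}^{2n}$ is trivial, with $n$
large. Adding the identity of $U'$ to the first restriction map gives a
morphism
\[
\Psi:\mathbb{R}^{2n}\to\mathcal{U}
\]
with kernel $H^0(E_\tau)$ at $\tau$. By Lemma \ref{Families},
$\mathcal{U}$ is the sum of $\bigoplus_{i\in J}H_i$ and a trivial
bundle, and it has rank $2n+g-1-e'$.

Let $Z\subset\mathbb{P}^{2n-1}(\mathbb{R})\times T$ be the compact set
of pairs $([\sigma],\tau)$ with $\Psi_\tau\sigma=0$, and let $\mu$ be
the tautological line bundle. A point of $Z$ defines an effective
divisor $E\in|E_\tau|$, the zero divisor of $\sigma$. We claim that on
$Z$ there is a morphism of bundles $\mathcal{F}\to\mathcal{G}$, all of
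whose kernels have dimension less than $k$, such that
\begin{equation}\label{class}
[\mathcal{G}]-[\mathcal{F}]=b+\mu\,(\deg B-[W])\quad\text{in }KO(Z).
\end{equation}

In case $(+)$ multiplication by $\sigma$ embeds $\mu\otimes V$ in $W$.
We take the restriction map $W/(\mu\otimes V)\to\mathbb{R}^{\deg B}$,
tensored with $\mu$. Its kernel has dimension $h^0(L(E))-v$.

In case $(-)$ we take $V\to\mathcal{G}=H^0(L|_E)$, whose kernel is
$V(-E)$. Then \eqref{class} follows from the exact sequences of bundles
\begin{gather*}
0\to\mu\otimes W\to H^0(L(B))\to H^0(L(B)|_E)\to0,\\
0\to\mu\otimes H^0(A_\tau(B)|_B)\to H^0(L(B)|_{E+B})\to H^0(L(B)|_E)\to0,\\
0\to H^0(L|_E)\to H^0(L(B)|_{E+B})\to H^0(L(B)|_B)\to0 .
\end{gather*}
This proves the claim.

Adding the identity of a bundle does not change the kernels. Moreover
bundles on $Z$ with the same class become isomorphic after adding a
trivial bundle. So for all sufficiently large $\alpha$ and $\beta$ we
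can give our morphism the form
\[
\Phi:\mathbb{R}^{2\alpha}\oplus(\mu\otimes\mathbb{R}^{2\beta})\to
\mathbb{R}^{2\alpha+b}\oplus(\mu\otimes\mathcal{W}).
\]
Here $\mathcal{W}$ is the sum of $\bigoplus_{i\in J'}H_i$ and a trivial
bundle, and it has rank $2\beta+g-1-a'$. Extend $\Phi$ continuously to
$\mathbb{P}^{2n-1}(\mathbb{R})\times T$. We use the same large numbers
$n,\alpha,\beta$ for all $m$.

Consider the representations
\[
\Lambda_0=\chi_0\otimes\mathbb{C}^n,\qquad
\Lambda_i=(\chi_0\chi_i\otimes\mathbb{C}^\alpha)\oplus
(\chi_i\otimes\mathbb{C}^\beta)\quad(1\leq i\leq k),
\]
and let $\Sigma$ be the product of their unit spheres. The group
$\Gamma$ acts on $\Sigma$ by signs, and trivially on $T$. To a point
$(\sigma,v_1,\dots,v_k,\tau)$ of $\Sigma\times T$ assign
\[
\Psi_\tau\sigma,\qquad\Phi_{\sigma,\tau}v_i\quad(1\leq i\leq k),\qquad
\langle v_i,v_{i'}\rangle\quad(1\leq i<i'\leq k).
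\]
Here $\sigma$ trivializes $\mu$, and the brackets denote the real inner
product. These quantities never vanish together, for otherwise $\Phi$
would have $k$ orthonormal vectors in its kernel at a point of $Z$.

Put $H_t^J=H_t$ for $t\in J$ and $H_t^J=\mathbb{C}$ otherwise, and
similarly for $J'$. After adding some zero components, the quantities
above form a nowhere vanishing $\Gamma$-equivariant section of the sum
of the complex bundles
\begin{gather*}
\chi_0\otimes\Bigl(\mathbb{C}^{n-p}\oplus\bigoplus_{t=1}^\gamma H_t^J\Bigr),
\qquad
\chi_i\otimes\Bigl(\mathbb{C}^{\beta-q}\oplus\bigoplus_{t=1}^\gamma H_t^{J'}\Bigr)
\quad(1\leq i\leq k),\\
\chi_0\chi_i\otimes\mathbb{C}^{\alpha+l}\quad(1\leq i\leq k),\qquad
\chi_i\chi_{i'}\quad(1\leq i<i'\leq k).
\end{gather*}

\medskip\noindent\emph{Second part of the proof.}
The Euler class of this sum vanishes in
$\mathbf{E}^0((E\Gamma\times_\Gamma\Sigma)\times T)$. Let $\theta_t$ be
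the Euler class of $H_t$. Then $\theta_t^2=0$, and the products of
distinct $\theta_t$ are part of a basis of $\mathbf{E}^*(T)$. So the
coefficient of $\theta_1\cdots\theta_\gamma$ in the Euler class
vanishes on $E\Gamma\times_\Gamma\Sigma$.

The Euler class of $\chi_i\otimes H_t$ is
$z_i+_F\theta_t=z_i+\varepsilon(z_i)\theta_t$, where $\varepsilon$ is a
power series with constant term 1. Put $x_i=z_0+_Fz_i$ and
\begin{gather*}
\widetilde Q=\sum_{i=0}^k\varepsilon(z_i)\prod_{i'\neq i}z_{i'},\qquad
Q'=\varepsilon(z_0)Y,\qquad
w=\prod_{1\leq i<i'\leq k}(z_i+_Fz_{i'}),\\
\Theta=w\,z_0^{n-p}\prod_{i=1}^kx_i^{\alpha+l}z_i^{\beta-q}.
\end{gather*}
An index $t$ contributes the factor $\widetilde Q$, $Q'$ or
$\widetilde Q-Q'$ according as it lies in $J\cap J'$, $J\setminus J'$
or $J'\setminus J$. So the coefficient in question is
\[
\Theta\,\widetilde Q^{\gamma-\gamma_1}(Q')^m(\widetilde Q-Q')^{\gamma_1-m}.
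\]
Multiply it by $\binom{\gamma_1}m$ and sum over $m$. We find that
$\Theta\widetilde Q^\gamma$ vanishes on $E\Gamma\times_\Gamma\Sigma$.

The Euler classes of the $\Lambda_i$ are $f_0=z_0^n$ and
$f_i=x_i^\alpha z_i^\beta$. They form a system of parameters of the
regular ring $\mathcal{D}$, hence a regular sequence. By Lemma
\ref{BorsukUlam} we get $\Theta\widetilde Q^\gamma\in(f_0,\dots,f_k)$
in $\mathcal{D}$.

Now let $S=\mathbb{W}[[z_0,\dots,z_k]]$. The map $S\to\mathcal{D}$ is
onto, and it maps $(z_0,\dots,z_k)$ onto the maximal ideal. Call the
homogeneous part of lowest degree of a series its \emph{leading form}.
We can lift each $z_I$ to an element of $S$ with leading form
$\sum_{i\in I}z_i$, and $\widetilde Q$ to an element with leading form
$Q$. From now on $x_i,w,\widetilde Q,\Theta,f_i$ denote the elements of
$S$ formed from these lifts and the variables $z_i$.

By \eqref{two}, the kernel of $S\to\mathcal{D}$ contains an element
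$2-\varphi$, where the leading form of $\varphi$ has degree
$\nu=2^{k+1}-1\geq3$ and is non-zero modulo 2. The ring $S/(2-\varphi)$
is regular of dimension $k+1$, so it equals $\mathcal{D}$. Therefore
\begin{equation}\label{relation}
\Theta\widetilde Q^\gamma\in(2-\varphi,f_0,\dots,f_k)\subset S .
\end{equation}

\medskip\noindent\emph{Third part of the proof.}
Let $\mathcal{R}\supset S$ be the ring of formal sums
$\sum_{i\geq i_0}R_i$, where $R_i$ is homogeneous of degree $i$ in
$\mathbb{W}[z_0,\dots,z_k,(z_0Y\Pi)^{-1}]$. The $x_i$ and the $f_i$ are
units in $\mathcal{R}$. The residue extends to
$\Res:\mathcal{R}\to\mathbb{W}$, and also to the analogous ring with
coefficients in $\mathbb{W}[1/2]$.

Define $\widetilde\omega$ and $\widetilde G$ by replacing $Q$ by
$\widetilde Q$, and $\Pi$ by $x_1\cdots x_k$, in $\omega$ and $G$. Put
$w'=w$ in case $(-)$ and $w'=w\,(x_1\cdots x_k)^l$ in case $(+)$. Then
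$w'\in S$, its leading form has degree $N_0$ and is non-zero modulo 2,
and
\[
\frac{\Theta\widetilde Q^\gamma}{f_0\cdots f_k}=\widetilde\omega w' .
\]
Consider the power series
\[
\zeta=\frac{w'}{2-\varphi}=\sum_{i\geq0}\frac{w'\varphi^i}{2^{i+1}}
\in\mathbb{W}[1/2][[z_0,\dots,z_k]] .
\]
A power series divided by $\prod_{i'\neq i}f_{i'}$ has residue zero,
because its expansion contains no negative power of $z_i$. So
\eqref{relation} implies
\begin{equation}\label{integral}
\Res(\widetilde\omega\,\zeta P')\in\mathbb{W}\qquad\text{for all }P'\in S.
\end{equation}

Let $N=\nu j+N_0$. The part of degree $N$ of $2^{j+1}\zeta$ has
coefficients in $\mathbb{W}$, and modulo 2 it is the leading form of
$w'\varphi^j$. Hence there is a multi-index $\mathbf{i}$ with
$|\mathbf{i}|=N$ such that the coefficient $\zeta_{\mathbf{i}}$ has
valuation exactly $-j-1$.

Let $\partial=\frac1{\mathbf{i}!}(\partial/\partial z)^{\mathbf{i}}$.
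If $F$ is one of the factors $z_i,x_i,\widetilde Q$, then a divided
derivative of order at most $N$ maps $F^{t+N}$ into $F^tS$. This holds
for every $t\geq0$, and for every integer $t$ when $F$ is a unit of
$\mathcal{R}$. By the Leibniz rule
$\partial(\widetilde\omega\widetilde G^NP)\in\widetilde\omega S$.
Integration by parts and \eqref{integral} now give
\[
\Res(\widetilde\omega\widetilde G^NP\cdot\partial\zeta)
=\pm\Res(\partial(\widetilde\omega\widetilde G^NP)\cdot\zeta)\in\mathbb{W}.
\]

To prove the proposition we may assume that $P$ is homogeneous and that
$\omega G^NP$ has degree $-k-1$. Then only the leading form of
$\widetilde\omega\widetilde G^NP$ and the constant term
$\zeta_{\mathbf{i}}$ of $\partial\zeta$ contribute to the left hand
side. So $\zeta_{\mathbf{i}}\Res(\omega G^NP)\in\mathbb{W}$, which means
that $2^{j+1}$ divides $\Res(\omega G^NP)$.
\end{proof}

\section{The relation between the real gonality and the real Clifford
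index}\label{section4}

\begin{theorem}\label{Clifford}
There is an absolute constant $C$ such that every real curve $X$ of
real Clifford index $c$ satisfies
\[
c+2\leq\gon(X)\leq c+C\log(c+2).
\]
\end{theorem}

\begin{proof}
Let $|D|=g^r_d$ compute the real Clifford index, so that $c=d-2r$.
Replacing $D$ by $K_X-D$ if necessary, we can assume $d\leq g-1$. In
particular $c\leq g-3$. The system $|D|$ is base point free, because
its base locus is a real divisor whose removal would lower $d-2r$.

Let $A$ belong to a pencil of degree $\gon(X)$. If $h^1(A)\geq2$, then
$c\leq\gon(X)-2$ by definition. Otherwise Riemann--Roch gives
$\gon(X)\geq g\geq c+3$. This proves the lower bound.

If $r=1$, then $\gon(X)\leq d=c+2$. So let $r\geq2$. Let $X'$ be the
normalization of the image of $X$ in $\mathbb{P}^r$, and let $n$ be the
degree of $X\to X'$.

Assume $n\geq2$. Subtracting $\lfloor(r-1)/2\rfloor$ conjugate pairs of
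points from the $g^r_{d/n}$ on $X'$ leaves a real pencil of degree at
most $d/n-r+2$. Pulling it back gives $\gon(X)\leq d-n(r-2)\leq c+4$.

Assume $n=1$. By Clifford's theorem $d\geq2r$, so Castelnuovo's
estimate \cite[Chapter III, Section 2]{ACGH} gives
$h^0(2D)\geq r+1+\min(d,2r-1)=3r$. Since $2d\leq2g-2$, we also have
$h^0(2D)\leq d+1$. Hence $d\geq3r-1$, which means $r\leq c+1$ and
$d\leq3c+2$. Moreover $g\leq d^2$, because $X_{\mathbb{C}}$ has a plane
model of degree $d$. So the number $\lambda$ of Theorem \ref{Secant} is
at most an absolute constant times $\log(c+2)$.

If $r\leq\lambda+1$, then $\gon(X)\leq d\leq c+2\lambda+2$. Otherwise
put $e=\lfloor2r-\lambda\rfloor$. Then
$1\leq e\leq\min(2r,d)-\lambda$ and $g-d+r\geq\lambda$. By Theorem
\ref{Secant} there is an effective real divisor $E$ of degree at least
$e$ with $h^0(D-E)\geq2$. Hence $\gon(X)\leq d-e\leq c+\lambda+1$.
\end{proof}

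The theorem can be read as a refinement of Clifford's inequality in
which the real gonality occurs with coefficient one.

\begin{corollary}
Let $X$ be a real curve of real gonality $n$. Every real divisor $D$
with $h^0(D)\geq2$ and $h^1(D)\geq2$ satisfies
\[
2\dim|D|\leq\deg D-n+C\log n .
\]
\end{corollary}

\begin{proof}
We have $\deg D-2\dim|D|\geq c\geq n-C\log(c+2)$ and $c+2\leq n$.
\end{proof}

\begin{corollary}
Let $n$ be the gonality of the complex curve $X_{\mathbb{C}}$. If the
Clifford index of $X_{\mathbb{C}}$ is computed by a real divisor, then
$\gon(X)\leq n+C\log n$.
\end{corollary}

\begin{proof}
In this case the real and the complex Clifford index agree, so
$c\leq n-2$.
\end{proof}

\section{Existence of real linear systems of large
dimension}\label{section5}

Because of the factor $2^{k+1}-1$ in Proposition \ref{Divisible}, one
application produces only about $\log g$ sections. However, case $(+)$
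keeps the sections already found, so it can be applied repeatedly.

\begin{theorem}\label{LargeRank}
There is an integer $g_0$ such that every real curve of genus
$g\geq g_0$ has a real $g^r_d$ with
\[
d\leq g-\sqrt g\qquad\text{and}\qquad
r\geq\frac{(\log g)^2}{13\log\log g}.
\]
\end{theorem}

\begin{proof}
Throughout, $g$ is large. Put $k=\lfloor(\log g)/4\rfloor$ and
$j=\lceil(\log g)^2\rceil$. Let $L$ have degree $g-1-y$ with
$\sqrt g\leq y\leq g-1$, and assume $h^0(L)\geq v$, where
$1\leq v\leq(\log g)^2$. Put $y'=\lfloor y/(k+2)\rfloor$ and $e=y-y'$.
We claim there is an effective divisor $E$ of degree $e$ or $e+1$ with
$h^0(L(E))\geq v+k$.

Suppose not. Then case $(+)$ of Proposition \ref{Divisible} applies,
with $a=g-1-y'$ and $4\leq N\leq g^{1/3}$. Put $m=\gamma-q+2N+1$. By
\eqref{sizes} we have $0\leq2m\leq y'+4N+9$. Since $e\geq(k+1)y'$ and
$y'\geq k(4N+9)+2N+7$, it follows that
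\[
2km\leq e-2N-7\leq2(p-N-1).
\]
Also $km\leq p\leq\gamma+4\leq\gamma+N$. Take $P=z_0^{p-N-1-km}$. Then
$\Res(\omega G^NP)$ is the coefficient of $z_0^{km}Y^{\gamma+N-m}$ in
$Q^{\gamma+N}$, which is
\[
\frac{(\gamma+N)!}{(m!)^k\,(\gamma+N-km)!}.
\]
This is a product of $k$ binomial coefficients. By Kummer's theorem each
has 2-adic valuation at most $\log(\gamma+N)\leq\log g$. So the residue
has valuation at most $k\log g\leq j$. This contradicts Proposition
\ref{Divisible} and proves the claim.

Passing from $L$ to $L(E)$ replaces $v$ by $v+k$. It replaces $y$ by
$y'$ or $y'-1$, both of which are at least $y/\log g$. Start with
$L=\mathcal{O}_X$, $v=1$ and $y=g-1$, and apply the claim
$t=\lfloor\log g/(3\log\log g)\rfloor$ times. At every stage
$y\geq(g-1)g^{-1/3}\geq\sqrt g$ and $v\leq1+tk\leq(\log g)^2$. We end
with a linear system of degree at most $g-\sqrt g$ and of dimension at
least $tk\geq(\log g)^2/(13\log\log g)$.
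\end{proof}

\begin{remark}
Two questions are not settled here. We do not know whether
$\gon(X)-\Cliff(X)$ is bounded by an absolute constant. The plane
curves of the introduction show that such a constant would be at least
4. We also do not know whether every real curve has a real $g^r_d$ with
$d\leq g-1$ and with $r$ as large as a fixed positive power of $g$. In
our argument the obstacle is the relation \eqref{two}, in which the
number of factors grows exponentially with $k$.
\end{remark}

\end{document}
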